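\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate,fullpage}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{observation}{Observation}
\newenvironment{claimproof}{\begin{proof}\renewcommand{\qedsymbol}{$\lrcorner$}}{\end{proof}}

\newcommand{\Oh}{\mathcal{O}}
\newcommand{\eg}{\mathrm{eg}}
\newcommand{\opt}{\mathrm{opt}}
\newcommand{\Hin}{H_{\mathrm{in}}}
\newcommand{\Hout}{H_{\mathrm{out}}}
\newcommand{\piece}[1]{G\langle #1\rangle}

\title{A Polylogarithmic Approximation for \\ the Euler Genus of General Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The \textsc{Euler Genus} problem asks for a crossing-free drawing of a graph on a surface of minimum Euler genus. We give a deterministic polynomial-time algorithm that embeds any graph of Euler genus $g$ in a surface of Euler genus $\Oh(g\log^8 g)$. The best previous guarantee for general graphs was $g^{\Oh(1)}$, due to Kawarabayashi and Sidiropoulos [STOC 2015]. A polylogarithmic approximation ratio was known for graphs of bounded degree.
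\end{abstract}

\section{Introduction}

A graph that is not planar can still be drawn without crossings on a more complicated surface. The sphere with $h$ handles has \emph{Euler genus} $2h$, and the sphere with $c$ crosscaps has Euler genus $c$. The Euler genus $\eg(G)$ of a graph $G$ is the smallest Euler genus of a surface in which $G$ embeds. Computing it is NP-hard~\cite{Thomassen89,Thomassen97}, although for each fixed surface an embedding can be found in linear time if one exists~\cite{Mohar99,KMR08}.

Much less is known about approximation. A constant ratio has not been ruled out, but for a long time nothing was known for general $n$-vertex graphs beyond the ratio $\Oh(n/g)$ that follows from Euler's formula, where $g=\eg(G)$. Chekuri and Sidiropoulos~\cite{CS18} showed how to embed a graph of bounded degree with Euler genus polynomial in $g$ and $\log n$. Kawarabayashi and Sidiropoulos~\cite{KS15} removed the degree restriction. Their algorithm achieves Euler genus $g^{\Oh(1)}$, which gives the ratio $\Oh(n^{1-\alpha})$ for a small constant $\alpha>0$. They later obtained the ratio $\Oh(\log^{2.5}n)$ for graphs of bounded degree~\cite{KS19}. As far as we know, it has remained open whether general graphs admit a polylogarithmic ratio, or even the ratio $n^{o(1)}$.

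\paragraph{Results}
We answer this question positively, with a ratio that depends only on the optimum.

\begin{theorem}\label{thm:main}
There is a deterministic polynomial-time algorithm that, given a graph $G$ of Euler genus $g$, outputs an embedding of $G$ in a surface of Euler genus $\Oh(g\log^8 g)$.
\end{theorem}

The algorithm is not given $g$. Adding one crosscap makes any surface nonorientable, so we also obtain an $\Oh(\log^8\opt)$-approximation for the nonorientable genus. The theorem does not cover the orientable genus. For graphs of bounded degree and large genus, the ratio of~\cite{KS19} remains the better one.

The proof has two main ingredients. The first is a reduction rule. Informally, a \emph{nest} is a planar part of the graph that meets the rest only along its boundary and contains many concentric cycles; see Definition~\ref{def:nest}. An edge in the middle of a nest is irrelevant already when the number of cycles is logarithmic in the genus.

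\begin{theorem}\label{thm:irrelevant}
There is a polynomial-time algorithm that, given a connected graph $G$, an integer $\lambda\ge1$, a nest of depth $60\lambda+3$ in $G$ with a central edge $e$, and an embedding of $G-e$ of Euler genus $h\le 2^\lambda$, outputs an embedding of $G$ of Euler genus at most $h$.
\end{theorem}

The second ingredient handles graphs that are close to having small treewidth. An \emph{$\eta$-modulator} of $G$ is a set $X\subseteq V(G)$, given together with a tree decomposition of $G-X$ whose bags have at most $\eta$ vertices.

\begin{theorem}\label{thm:embed}
There is a polynomial-time algorithm that, given a graph $G$, integers $g,\eta\ge 1$, and an $\eta$-modulator $X$ of $G$, either correctly concludes that $\eg(G)>g$ or outputs an embedding of $G$ of Euler genus $\Oh(\eta|X|+\eta^2g)$.
\end{theorem}

To connect the two, we show that one can always find either a nest or an $\Oh(\log g)$-modulator of size $\Oh(g\log^7g)$.

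\paragraph{Techniques}
Our algorithm shares some steps with the one that Jansen and Pilipczuk~\cite{JP18} used for \textsc{Chordal Vertex Deletion}. They compute a first modulator by recursing on balanced separators. They then \emph{tidy} it, using a packing of obstructions that overlap only in the modulator. Finally, they mark bags of a tree decomposition and take lowest common ancestors, until every remaining component is simple and attaches through two bags and the modulator. Irrelevant vertices are discarded along the way. In their work the tidy modulator is the skeleton of a kernel. In ours it is the set of vertices at which handles are attached, so it essentially has to be of size linear in $g$.

Several ideas come from earlier work. The marking of bags goes back to protrusion decompositions~\cite{Meta16,FLMS12}. Jansen and W\l{}odarczyk~\cite{JW22} adapted tidying to \textsc{Vertex Planarization}, where they make each component planar together with its neighborhood; we aim for essentially the same property. To bound the number of marked bags we use a counting argument of Joret and Wood~\cite{JW10}, which is based on the additivity of the Euler genus. This argument is what allows vertices of unbounded degree.

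Removing flat parts of the graph is also the first step in~\cite{CS18,KS15,KS19}. The logarithmic depth in Theorem~\ref{thm:irrelevant} is inspired by Houdaigoui and Kawarabayashi~\cite{HK25}. They showed that a minimal excluded minor for a surface of Euler genus $g$ has only $\Oh(\log g)$ nested contractible cycles, improving a linear bound of Seymour. We need a constructive statement that applies to an arbitrary embedding, and we give a self-contained proof. Since the rule loses nothing, we can apply it any number of times without tracking how the nests overlap.

\paragraph{Motivation}
Many algorithms for planar graphs extend to surfaces, with guarantees that depend on the genus. They usually need an embedding as part of the input, and exact algorithms for finding one take time exponential in the genus. By Theorem~\ref{thm:main}, an algorithm that works on arbitrary surfaces can compute its own embedding in polynomial time, at the price of replacing $g$ by $\Oh(g\log^8g)$ in its guarantee.

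\paragraph{Related work}
Chen, Kanchi, and Kanevsky~\cite{CKK97} showed that approximating the genus with a small additive error is NP-hard. Jing and Mohar~\cite{JM18} gave an approximation scheme for dense graphs. Approximation algorithms for planarization by vertex deletion appear in~\cite{CS18,KS17,JW22}. That problem measures something different, as a large toroidal grid has constant genus but needs many deletions. The order of minimal excluded minors for a surface was recently shown to be almost quadratic in the Euler genus~\cite{HK26}.

\paragraph{Organization}
Section~\ref{s:prelim} collects definitions and known results, and Section~\ref{s:informal} outlines the algorithm. We prove Theorem~\ref{thm:irrelevant} in Section~\ref{s:irrelevant} and show how to find nests in Section~\ref{s:nests}. Section~\ref{s:tidy} contains the tidying procedure and the proof of Theorem~\ref{thm:embed}. Section~\ref{s:shrink} shrinks the modulator, and Section~\ref{s:algorithm} proves Theorem~\ref{thm:main}.

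\section{Preliminaries}\label{s:prelim}

Graphs are finite and simple, unless we call them multigraphs. Logarithms are binary, and inside asymptotic bounds $\log x$ stands for $\max(1,\log x)$. We identify a connected component with its vertex set. For $K\subseteq V(G)$, we write $N(K)$ for the set of vertices outside $K$ that have a neighbor in $K$. The graph $\piece{K}$ has vertex set $K\cup N(K)$ and contains the edges of $G$ with at least one end in $K$.

For a cycle $C$ of $G$, a \emph{$C$-bridge} is either a chord of $C$ or a graph $\piece{K}$ for a component $K$ of $G-V(C)$. The vertices that a bridge shares with $C$ are its \emph{attachments}.

Several of our algorithms receive an integer $g$, and their analysis assumes that $\eg(G)\le g$. Such an algorithm checks the bounds that we prove for it, and concludes that $\eg(G)>g$ if one of them fails.

\paragraph{Embeddings}
We refer to~\cite{MT01} for background. Embeddings are stored as rotation systems with edge signatures. Fix an embedding of $G$. For a subgraph $H$, let $\gamma(H)$ be the sum, over the components of $H$, of the Euler genus of the induced embedding. This quantity does not increase when vertices or edges are deleted. It is unchanged when an edge other than a loop is contracted. In particular,
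\begin{equation}\label{eq:disjoint}
\gamma(H_1)+\dots+\gamma(H_q)\le\gamma(G)\qquad\text{for vertex-disjoint subgraphs } H_1,\dots,H_q .
\end{equation}
A connected embedded multigraph with $n$ vertices, $m$ edges and $f$ faces has Euler genus $2-n+m-f$. The parameter $\eg$ is minor-monotone and is additive over components.

\begin{proposition}[Euler's formula]\label{prop:euler}
An $n$-vertex graph of Euler genus at most $g$ has at most $3n+3g$ edges. If it is bipartite, then it has at most $2n+2g$ edges.
\end{proposition}

\begin{proposition}[{\cite{Archdeacon86,Miller87}; see also~\cite{JW10}}]\label{prop:additive}
If graphs $G_1$ and $G_2$ have at most two vertices in common, then $\eg(G_1\cup G_2)\ge\eg(G_1)+\eg(G_2)$.
\end{proposition}

Consider a graph drawn in a disjoint union of surfaces. A path $P$ of the graph is \emph{exposed} if some closed disk has $P$ on its boundary and meets the drawing only in $P$. A single vertex is always exposed.

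\begin{observation}\label{obs:glue}
Two vertex-disjoint exposed paths of the same length can be identified, with a prescribed correspondence between their ends, while increasing the total Euler genus by at most $2$. Exposed paths that are disjoint from both remain exposed.
\end{observation}
\begin{proof}
Choose thin disjoint disks along the two paths and remove their interiors. Glue the two boundary circles so that the paths match. This forms a connected sum or adds a possibly twisted handle.
\end{proof}

This operation is easily carried out on rotation systems.

\paragraph{Tree decompositions}
We write a tree decomposition as $(T,\beta)$, where $\beta(t)$ is the bag of node $t$. When $T$ is rooted, $V_t$ denotes the union of the bags in the subtree of $t$. Every tree decomposition of an $n$-vertex graph has a bag whose removal leaves components with at most $n/2$ vertices.

\begin{proposition}[\cite{GHT84,DMW17}]\label{prop:tw}
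An $n$-vertex graph of Euler genus $g$ has treewidth $\Oh(\sqrt{(g+1)n})$.
\end{proposition}

\begin{proposition}[\cite{BGHK95}]\label{prop:twapx}
Given an $n$-vertex graph of treewidth $w$, one can compute a tree decomposition of width $\Oh(w\log n)$ in polynomial time.
\end{proposition}

\paragraph{Honeycombs and nests}
Take the hexagons of the hexagonal lattice that are at most $r$ steps away from a fixed hexagon, where a step moves to an adjacent hexagon. A \emph{honeycomb of radius $r$} is a subdivision of the graph that they form. Its \emph{rings} $C_0,\dots,C_r$ are the outer cycles of the concentric honeycombs of radius $0,\dots,r$, and they are pairwise disjoint.

For $r\ge1$, a honeycomb is a subdivision of a $3$-connected cubic planar graph. By Whitney's theorem, the faces of each of its embeddings in the sphere are the hexagons and $C_r$. The unsubdivided honeycomb has maximum degree three and is a minor of a grid of side $\Oh(r)$. The algorithmic grid theorem for planar graphs therefore gives the following.

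\begin{proposition}[\cite{RST94,GT11}]\label{prop:grid}
Given a planar graph and an integer $r\geq 1$, one can find in polynomial time either a subgraph that is a honeycomb of radius $r$, or a tree decomposition of width $\Oh(r)$.
\end{proposition}

\begin{definition}\label{def:nest}
A \emph{nest of depth $r$} in $G$ consists of a subgraph $D$, drawn without crossings in a closed disk, and pairwise disjoint cycles $C_0,\dots,C_r$ of $D$ such that:
\begin{enumerate}[(i)]
\item $C_r$ is the boundary of the disk, and $C_{i-1}$ is drawn inside $C_i$ for $1\le i\le r$;
\item\label{nest:closed} every edge of $G$ with an end in $V(D)\setminus V(C_r)$ belongs to $D$;
\item\label{nest:conn} some $2$-connected subgraph of $D$ contains $C_0,\dots,C_r$.
\end{enumerate}
The edges of $C_0$ are the \emph{central} edges of the nest.
\end{definition}

\section{Informal description of the algorithm}\label{s:informal}

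Suppose that we have guessed $g$. We fix $\lambda=\Oh(\log g)$ such that $2^\lambda$ exceeds the genus of the embedding that we are going to produce, and we set $\eta=\Oh(\lambda)$. The algorithm has three phases.

\begin{enumerate}
\item Starting from $X=V(G)$, we repeatedly halve the $\eta$-modulator $X$ or delete a central edge of a nest. We stop when $|X|=\Oh(g\lambda^7)$.
\item We embed the remaining graph with Euler genus $\Oh(g\lambda^8)$.
\item We put the deleted edges back in reverse order, without increasing the genus.
\end{enumerate}

\paragraph{Phase 1.}
If $X$ is much larger than $g$, then a few vertices separate $G$ into regions that each contain few vertices of $X$. At most $g$ regions are nonplanar. Each planar region has small treewidth or contains a honeycomb. Among any $2g+1$ disjoint honeycombs, one gives a nest. So if no nest is found, then the vertices of $X$ are needed in at most $3g$ regions, and $X$ shrinks.

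\paragraph{Phase 2.}
We enlarge $X$ to a set $Y$ such that $\piece{K}$ is planar for each component $K$ of $G-Y$. Components with three or more neighbors have only $\Oh(|Y|+g)$ neighbors in total, so we can afford a handle for each of these neighbors. Almost all other components can be drawn at a vertex or along an edge, at no cost.

\paragraph{Phase 3.}
The given embedding of $G-e$ may draw the nest in a very nonplanar way. We divide the nest into annuli. Redrawing everything inside a suitable cycle of one annulus costs at most a constant times the genus used by that annulus. It also frees the genus used by the annuli further inside. If the cost exceeded the gain for every annulus, then the genus would grow exponentially from the center outwards. This is impossible when there are more than $\Oh(\lambda)$ annuli.

\section{Irrelevant edges}\label{s:irrelevant}

In this section we prove Theorem~\ref{thm:irrelevant}. Let the nest be $D,C_0,\dots,C_{3k}$, where $k=20\lambda+1$. Let $\Pi$ be the given embedding of $G-e$. The function $\gamma$ and the sides of a path always refer to $\Pi$. The words \emph{inside} and \emph{outside} refer to the drawing of $D$.

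For $1\le j\le k$, let $Z_j$ be the subgraph of $D$ drawn in the closed annulus between $C_{3j-2}$ and $C_{3j}$. These are vertex-disjoint subgraphs of $G-e$. Put $\gamma_j=\gamma(Z_j)$ and $s_j=\gamma_1+\dots+\gamma_j$, with $s_0=0$. By~\eqref{eq:disjoint} we have $s_k\le h$.

\begin{claim}\label{cl:growth}
There is an index $j$ with $28\gamma_j\le s_{j-1}$.
\end{claim}
\begin{claimproof}
Otherwise $s_1\ge1$, and $s_j>\frac{29}{28}s_{j-1}$ for all $j$. Since $(29/28)^{20}>2$, this gives $s_k>2^\lambda\ge h$, a contradiction.
\end{claimproof}

Fix such an index $j$. We call $C_{3j-2}$ the \emph{inner ring} and $C_{3j}$ the \emph{outer ring}.

\subsection{Choosing a cycle}

Start with $C=C_{3j-1}$. Suppose that $D$ contains a path that has two distinct ends on $C$, is otherwise drawn outside $C$, and avoids the outer ring. Then we reroute $C$ along this path so that the disk bounded by $C$ grows. We repeat this for as long as possible. The final cycle $C$ lies strictly between the two rings.

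Let $A$ and $B$ be the $C$-bridges of $G$ that contain the inner and the outer ring, respectively. By Definition~\ref{def:nest}(\ref{nest:closed}), they are distinct and $A$ is a subgraph of $D$ drawn inside $C$. As $G$ is connected, $A-V(C)$ contains $e$ and $Z_1,\dots,Z_{j-1}$.

Call the remaining $C$-bridges \emph{local}. A local bridge has an attachment and avoids the outer ring, so it is a subgraph of $D$ as well. If it is drawn outside $C$, then it has only one attachment, by the choice of $C$. In that case we redraw it inside $C$, next to this attachment. We now have a drawing of $C$, $A$, and all local bridges in a disk $\Delta$ bounded by $C$.

By Definition~\ref{def:nest}(\ref{nest:conn}), the bridge $A$ has at least two attachments. They cut $C$ into subpaths, which we call \emph{gaps}. A local bridge does not cross $A$ in $\Delta$, so all its attachments lie in one gap. We assign it to such a gap.

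Let $A^\circ$ and $B^\circ$ be the components of $Z_j-V(C)$ that contain the inner and the outer ring, respectively. An \emph{outer edge} is an edge of $B$ with an end on $C$. The other end of an outer edge lies in $B^\circ$. Indeed, it is joined to the outer ring by a path that avoids $C$, and this path stays in $Z_j$ until it first reaches the ring. In the same way, each edge of $A$ with an end on $C$ has its other end in $A^\circ$.

Suppose first that $\gamma_j=0$. Then $\Pi$ induces an embedding in the sphere of the graph formed by $C$, $B^\circ$, and the outer edges. Since $B^\circ$ is connected, all outer edges lie on one side of $C$. Hence $C$ bounds a face of the embedding induced on $B\cup C$. Placing $\Delta$ in this face gives an embedding of $G$ of Euler genus $\gamma(B\cup C)\le h$. From now on we assume that $\gamma_j\ge1$.

\subsection{Splitting the cycle into few segments}

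Cut $C$ open at an attachment of $A$ and view it as a path. A subpath is \emph{one-sided} if all outer edges at its interior vertices leave it on the same side in $\Pi$. We partition $C$ greedily into \emph{segments} $R_1,\dots,R_p$, each a union of consecutive gaps. A segment begins with the first unused gap. We append the following gap as long as the resulting path is one-sided.

A segment is \emph{short} if it is a single gap, and \emph{long} otherwise. Long segments are one-sided. The $p$ vertices of $C$ at which segments end are called \emph{breakpoints}.

\begin{claim}\label{cl:segments}
We have $p\le 7\gamma_j$.
\end{claim}
\begin{claimproof}
For each odd $i<p$, consider the path formed by $R_i$ and the first gap of $R_{i+1}$, and let $Q_i$ be its interior. This path is not one-sided and has at least two gaps. So $Q_i$ contains an attachment of $A$, and two outer edges leave $Q_i$ on opposite sides. There are $q=\lfloor p/2\rfloor$ paths $Q_i$, and they are vertex-disjoint. We show that $q\le3\gamma_j$, which gives $p\le 6\gamma_j+1\le7\gamma_j$. We may assume that $q\ge3$.

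Take the subgraph of $Z_j$ that consists of $C$, spanning trees of $A^\circ$ and $B^\circ$, and three further edges for each $Q_i$. These are one edge from $Q_i$ to $A^\circ$ and two outer edges that leave $Q_i$ on opposite sides. Contract the two trees. Contract edges of $C$ so that $C$ becomes a cycle of length $q$ in which each $Q_i$ is represented by its own vertex $v_i$.

We obtain a connected loopless embedded multigraph with $q+2$ vertices, $4q$ edges, and Euler genus at most $\gamma_j$. Its only parallel edges are the two outer edges at each $v_i$. They are separated by the two cycle edges in the rotation at $v_i$, so they do not bound a face. Thus every face has length at least three, and there are at most $8q/3$ faces. Euler's formula yields
\[
\gamma_j\ \ge\ 2-(q+2)+4q-\tfrac{8q}{3}\ =\ \tfrac q3 .\qedhere
\]
\end{claimproof}

\subsection{Redrawing the inside}

We write $G$ as the union of two subgraphs.
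\begin{itemize}
\item $\Hout$ consists of $B$, the cycle $C$, and the local bridges assigned to short segments.
\item $\Hin$ consists of $A$, the interiors of the long segments, and the local bridges assigned to gaps of long segments.
\end{itemize}
Their intersection consists of the breakpoints and the interiors of the long segments. These form at most $2p$ vertex-disjoint paths, which we call the \emph{shared paths}.

The graph $\Hout$ is a subgraph of $G-e$, and we keep the embedding that $\Pi$ induces on it. It is vertex-disjoint from $Z_1,\dots,Z_{j-1}$, so~\eqref{eq:disjoint} gives $\gamma(\Hout)\le h-s_{j-1}$. In $\Hout$, an interior vertex of a long segment is incident only with edges of $C$ and with outer edges. Long segments are one-sided, so all shared paths are exposed in $\Hout$.

We embed $\Hin$ in a sphere using its drawing in $\Delta$. The shared paths lie on the boundary of $\Delta$, so they are exposed in $\Hin$ too. Now we identify the two copies of each shared path by Observation~\ref{obs:glue}. By Claims~\ref{cl:segments} and~\ref{cl:growth}, the resulting embedding of $G$ has Euler genus at most
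\[
h-s_{j-1}+4p\ \le\ h-s_{j-1}+28\gamma_j\ \le\ h .
\]
All steps take polynomial time, and Theorem~\ref{thm:irrelevant} follows. \qed

\section{Finding a nest}\label{s:nests}

A honeycomb need not give a nest, because the rest of the graph may attach to its interior. The next lemma shows that this cannot happen to many disjoint honeycombs. Its algorithm uses only planarity tests.

\begin{lemma}\label{lem:nest}
There is a polynomial-time algorithm that, given a connected graph $G$, integers $g,r\ge1$, and $2g+1$ vertex-disjoint honeycombs of radius $3r+1$ in $G$, either correctly concludes that $\eg(G)>g$ or finds a nest of depth $r$.
\end{lemma}
\begin{proof}
Each given honeycomb contains three honeycombs of radius $r$ that have no hexagon in common; take their centers on a line, $2r+1$ steps apart. We call them \emph{candidates}. For a candidate $W$ with rings $C_0,\dots,C_r$, let $D$ be the union of $C_r$ and the $C_r$-bridge of $G$ that contains $C_{r-1}$. Note that $W\subseteq D$.

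If $D$ is planar, then we can draw it in a disk bounded by $C_r$, as $C_r$ has only one bridge in $D$. This drawing restricts to the unique drawing of $W$, so the rings are nested. Thus $D,C_0,\dots,C_r$ is a nest. The algorithm tests $D$ for planarity for every candidate. It remains to show that some test succeeds when $\eg(G)\le g$.

Fix an embedding of $G$ in a surface $\Sigma$ of Euler genus at most $g$. By~\eqref{eq:disjoint}, at least $g+1$ of the given honeycombs $W_i$ have $\gamma(W_i)=0$. Take pairwise disjoint thin closed neighborhoods $F_i$ of these honeycombs in $\Sigma$. Each $F_i$ is a sphere with holes, and the holes correspond to the hexagons and the outer cycle of $W_i$. A hole of $F_i$ is \emph{trivial} if its boundary circle bounds a disk in $\Sigma$ that meets $F_i$ only in this circle.

\begin{claim}
At most $g$ of the surfaces $F_i$ have three or more nontrivial holes.
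\end{claim}
\begin{claimproof}
Suppose that there are $q\ge1$ such surfaces. Fill in their trivial holes with the corresponding disks, obtaining surfaces $F_i'$ of Euler characteristic at most $-1$. None of these $F_i$ lies in a disk of $\Sigma$, since then all but one of its holes would be trivial. In particular, none lies in a disk that was added to another. Hence the $F_i'$ are pairwise disjoint.

No component of the closure of $\Sigma\setminus\bigcup_iF_i'$ is a disk, because its boundary would be a trivial hole that was not filled in. So each such component has Euler characteristic at most $0$. Summing up, we get $2-g\le\chi(\Sigma)\le-q$.
\end{claimproof}

Some $F_i$ therefore has at most two nontrivial holes. For one of the three candidates in $W_i$, all hexagons give trivial holes. The outer ring $C_r$ of this candidate then bounds a disk in $\Sigma$ that contains $C_{r-1}$. The $C_r$-bridge containing $C_{r-1}$ cannot leave this disk, so $D$ is planar.
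\end{proof}

\section{Tidying a modulator}\label{s:tidy}

We call a set $Y\subseteq V(G)$ \emph{tidy} if $\piece{K}$ is planar for every component $K$ of $G-Y$. In this section we extend a modulator to a tidy set, and then turn the tidy set into an embedding.

\subsection{Counting obstructions}

The second part of the following lemma follows an argument of Joret and Wood~\cite{JW10}.

\begin{lemma}\label{lem:count}
Let $\eg(G)\le g$, and let $K_1,\dots,K_q$ be pairwise disjoint connected vertex sets with no edges between them.
\begin{enumerate}[(a)]
\item\label{count:three} Suppose that each $K_i$ has at least three neighbors in a set $Z$ that is disjoint from $K_1,\dots,K_q$. Then $q\le2|Z|+2g$ and $\sum_i|N(K_i)\cap Z|\le6|Z|+6g$.
\item\label{count:nonplanar} Suppose that each $K_i$ has at most $b$ neighbors and that each $\piece{K_i}$ is nonplanar. Then $q\le(2b+3)g$.
\end{enumerate}
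\end{lemma}
\begin{proof}
For (\ref{count:three}), contract each $K_i$ to a vertex and keep the bipartite graph between these vertices and $Z$. It has $m=\sum_i|N(K_i)\cap Z|$ edges. By Proposition~\ref{prop:euler}, $3q\le m\le2(q+|Z|)+2g$, and both bounds follow.

For (\ref{count:nonplanar}), choose a maximal sequence of distinct graphs $\piece{K_i}$ in which every graph shares at most two vertices with the union of its predecessors. By Proposition~\ref{prop:additive}, the sequence has at most $g$ members. Let $Z$ be the union of their sets $N(K_i)$, so $|Z|\le bg$. By maximality, every other set $K_i$ has at least three neighbors in $Z$. By (\ref{count:three}), there are at most $2bg+2g$ such sets.
\end{proof}

\subsection{Marking bags}

\begin{lemma}\label{lem:tidy}
There is a polynomial-time algorithm that, given $G$, integers $g,\eta\ge1$, and an $\eta$-modulator $X$, either correctly concludes that $\eg(G)>g$ or computes a tidy set $Y\supseteq X$ such that $|Y|=\Oh(\eta|X|+\eta^2g)$ and every component of $G-Y$ has at most $2\eta+2$ neighbors.
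\end{lemma}
\begin{proof}
Let $(T,\beta)$ be the given tree decomposition of $G-X$. We may assume that $T$ is rooted, that the root has an empty bag, and that each node has at most two children. Call a connected set $K\subseteq V(G)\setminus X$ \emph{faulty} if it has at least three neighbors in $X$ or $\piece{K}$ is nonplanar. A connected subset of a set that is not faulty is not faulty either.

We mark nodes of $T$. At any moment, $Y$ denotes the union of $X$ and the bags of the marked nodes. We process the nodes from the leaves up, and at node $t$ we do the following.
\begin{enumerate}
\item\label{step:faulty} For each child $c$ of $t$, check whether some component $K\subseteq V_c$ of $G-(Y\cup\beta(t))$ is faulty. If so, \emph{record} one such $K$ and mark both $c$ and $t$.
\item\label{step:lca} If the subtrees of two children of $t$ both contain a marked node, then mark $t$.
\end{enumerate}
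After $t$ is processed, the marked nodes in its subtree are closed under lowest common ancestors.

\begin{claim}\label{cl:invariant}
From the moment $t$ has been processed, no connected subset of $V_t\setminus(Y\cup\beta(t))$ is faulty.
\end{claim}
\begin{claimproof}
Such a set lies in $V_c$ for a single child $c$ of $t$. If Step~\ref{step:faulty} recorded nothing for $c$, then the set lies in a component that was found not to be faulty. Otherwise $c$ is marked. Then the set avoids $\beta(c)$, and we apply the claim to $c$ by induction.
\end{claimproof}

\begin{claim}\label{cl:recorded}
The recorded sets are pairwise disjoint and have no edges between them. Each has at most $2\eta$ neighbors outside $X$.
\end{claim}
\begin{claimproof}
Let $K$ be recorded for the child $c$ of $t$. Once $c$ and $t$ are marked, we have $N(K)\cup\beta(c)\subseteq Y$. A set recorded later is connected and avoids $N(K)\cup\beta(c)$. If it met $K$, then it would lie in $K\setminus Y\subseteq V_c\setminus(Y\cup\beta(c))$, contradicting Claim~\ref{cl:invariant} for $c$. So it avoids $K\cup N(K)$.

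Now consider the moment just before $K$ is recorded. Each neighbor of $K$ outside $X$ lies in $\beta(t)$ or in a marked bag. If the subtree of $c$ has no marked node, then all these neighbors lie in $\beta(t)$. Otherwise this subtree has a unique topmost marked node $t'$. The set $K$ is connected and avoids $\beta(t')$, and by Claim~\ref{cl:invariant} it is not contained in $V_{t'}$. So it avoids $V_{t'}$. Hence its neighbors outside $X$ lie in $\beta(t)\cup\beta(t')$.
\end{claimproof}

By Lemma~\ref{lem:count}(\ref{count:three}), at most $2|X|+2g$ recorded sets have three or more neighbors in $X$. Every other recorded set $K$ has at most $2\eta+2$ neighbors, and $\piece{K}$ is nonplanar. By Lemma~\ref{lem:count}(\ref{count:nonplanar}), there are at most $(4\eta+7)g$ of these. Step~\ref{step:faulty} marks at most two nodes per recorded set, and Step~\ref{step:lca} at most doubles the number of marks. This gives the bound on $|Y|$.

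By Claim~\ref{cl:invariant} for the root, no component $K$ of $G-Y$ is faulty. Thus $Y$ is tidy and $K$ has at most two neighbors in $X$. The bags that meet $K$ lie in one component of $T$ minus the marked nodes. As the marked nodes are closed under lowest common ancestors, this component is adjacent to at most two of them. Their bags contain $N(K)\setminus X$.
\end{proof}

\subsection{From a tidy set to an embedding}

\begin{proof}[Proof of Theorem~\ref{thm:embed}]
Compute a tidy set $Y$ by Lemma~\ref{lem:tidy}. It suffices to embed $G$ with Euler genus $\Oh(|Y|+g)$.

Let $\Gamma_0$ be the simple graph obtained from $G[Y]$ by adding the edge $uv$ whenever some component $K$ of $G-Y$ has $N(K)=\{u,v\}$. This is a minor of $G$, so it has at most $3|Y|+3g$ edges. Choose an arbitrary embedding of $\Gamma_0$. Its Euler genus is at most $|E(\Gamma_0)|$.

We add the components $K$ of $G-Y$ one by one. If $|N(K)|\le1$, then we draw $\piece{K}$ in a small disk, at no cost. If $N(K)=\{u,v\}$ and $\piece{K}+uv$ is planar, then we draw $\piece{K}$ in a thin strip along the edge $uv$, again at no cost. We call all other components \emph{costly}. For a costly component $K$, we embed a copy of $\piece{K}$ in a sphere and identify each vertex of $N(K)$ with its copy. By Observation~\ref{obs:glue}, this adds at most $2|N(K)|$ to the Euler genus. Finally, we delete the edges of $\Gamma_0$ that are not in $G$.

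It remains to bound the sum of $|N(K)|$ over the costly components. Those with at least three neighbors contribute at most $6|Y|+6g$, by Lemma~\ref{lem:count}(\ref{count:three}). Group the others into disjoint couples $K,K'$ with $N(K)=N(K')=\{u,v\}$, leaving at most one ungrouped component per edge $uv$ of $\Gamma_0$. The graph $\piece{K}\cup\piece{K'}$ contains a subdivision of $\piece{K}+uv$, so it is nonplanar. It shares at most two vertices with the union of the graphs of the other couples. By Proposition~\ref{prop:additive}, there are at most $g$ couples. Hence at most $2g+|E(\Gamma_0)|$ costly components have exactly two neighbors, and the total cost is $\Oh(|Y|+g)$.
\end{proof}

\section{Shrinking the modulator}\label{s:shrink}

This section provides the step that is repeated in Phase~1. We begin with a standard consequence of the separator theorem, in a form that does not need an embedding.

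\begin{lemma}\label{lem:division}
Given an $n$-vertex graph $\Gamma$ of Euler genus at most $g$ and an integer $L\ge1$, one can compute in polynomial time a set $S$ of size $\Oh(\sqrt{gn}\log^2n+n\log n/\sqrt L)$ such that every component of $\Gamma-S$ has at most $L$ vertices.
\end{lemma}
\begin{proof}
Start with $S=\emptyset$. While $\Gamma-S$ has a component $H$ with more than $L$ vertices, compute a tree decomposition of $H$ by Proposition~\ref{prop:twapx}. Add to $S$ a bag whose removal splits $H$ into components of at most half its size. By Proposition~\ref{prop:tw}, this bag has $\Oh(\sqrt{(\eg(H)+1)|H|}\cdot\log n)$ vertices.

For a fixed $i$, the processed components with $2^i<|H|\le2^{i+1}$ are pairwise disjoint. There are at most $n/2^i$ of them, and their Euler genera add up to at most $g$. By the Cauchy--Schwarz inequality,
\[
\sum_H\sqrt{(\eg(H)+1)|H|}\ \le\ \sqrt{(g+n/2^i)\,n}\ \le\ \sqrt{gn}+n/2^{i/2}.
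\]
Summing over the $\Oh(\log n)$ values of $i$ with $L<2^{i+1}$ and $2^i<n$ proves the lemma.
\end{proof}

For an integer $\lambda\ge1$, put $r=60\lambda+3$. Fix an absolute integer constant $c_0$ such that Proposition~\ref{prop:grid}, applied with radius $3r+1$, returns bags of size at most $\eta:=c_0\lambda$.

\begin{lemma}\label{lem:shrink}
There are an absolute constant $c_2$ and a polynomial-time algorithm with the following behavior. Its input is a connected graph $G$, integers $g,\lambda\ge1$ with $g\le2^\lambda$, and an $\eta$-modulator $X$ with $|X|\ge c_2g\lambda^7$. It either correctly concludes that $\eg(G)>g$, or finds a nest of depth $r$, or finds an $\eta$-modulator of size at most $|X|/2$.
\end{lemma}
\begin{proof}
Write $s=|X|$, and let $L=\lceil c_1\lambda^4\log^2s\rceil$ for a constant $c_1$ to be chosen. Compute $Y\supseteq X$ by Lemma~\ref{lem:tidy}. As $s\ge g\lambda$, we have $|Y|=\Oh(\lambda s)$.

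Let $\Gamma_0$ be the graph on $Y$ from the proof of Theorem~\ref{thm:embed}. We obtain $\Gamma$ from $\Gamma_0$ by adding, for each component $K$ of $G-Y$ with at least three neighbors, a vertex $v_K$ adjacent to $N(K)$. Then $\Gamma$ is a minor of $G$. By Lemma~\ref{lem:count}(\ref{count:three}), it has $\Oh(\lambda s)$ vertices. Apply Lemma~\ref{lem:division} to $\Gamma$ and $L$, obtaining a set $S$, and let
\[
S'=(S\cap Y)\cup\bigcup_{v_K\in S}N(K).
\]

\begin{claim}\label{cl:regions}
Each component of $G-S'$ contains at most $L$ vertices of $X$. If $c_1$ and $c_2$ are large enough, then $|S'|\le s/4$ and $3gL\le s/4$.
\end{claim}
\begin{claimproof}
A path in $G-S'$ between two vertices of $Y$ cannot pass through a component $K$ with $v_K\in S$. It therefore gives a walk between the same vertices in $\Gamma-S$. This proves the first statement, as $X\subseteq Y$.

We have $|S'|\le(2\eta+2)|S|$ and $\log|V(\Gamma)|=\Oh(\log s)$. Lemma~\ref{lem:division} yields
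\[
|S'|=\Oh\Bigl(\sqrt{g\lambda^3s}\,\log^2s\Bigr)+\Oh\bigl(s/\sqrt{c_1}\bigr).
\]
Choose $c_1$ so that the second term is at most $s/8$. At $s=c_2g\lambda^7$ we have $\log s\le(8+\log c_2)\lambda$, because $g\le2^\lambda$. The functions $s/\log^4s$ and $s/\log^2s$ are increasing for large $s$. So for large $c_2$ and all $s\ge c_2g\lambda^7$,
\[
\frac{g\lambda^3\log^4s}{s}\le\frac{(8+\log c_2)^4}{c_2}
\qquad\text{and}\qquad
\frac{g\lambda^4\log^2s}{s}\le\frac{(8+\log c_2)^2}{c_2}.
\]
Both right-hand sides tend to zero as $c_2$ grows. We can thus choose $c_2$ so that the first term is at most $s/8$ and $3gL\le s/4$.
\end{claimproof}

We test each component of $G-S'$ for planarity. At most $g$ of them are nonplanar. To each planar component we apply Proposition~\ref{prop:grid} with radius $3r+1$. If this returns a honeycomb in at least $2g+1$ components, then Lemma~\ref{lem:nest} completes the proof.

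Otherwise, all but at most $3g$ components of $G-S'$ have received a tree decomposition with bags of size at most $\eta$. Call the remaining components \emph{exceptional}. Let $X'$ consist of $S'$ and the vertices of $X$ that lie in exceptional components. What remains of an exceptional component is a subgraph of $G-X$, and we decompose it by restricting the given tree decomposition. Hence $X'$ is an $\eta$-modulator. By Claim~\ref{cl:regions}, $|X'|\le|S'|+3gL\le s/2$.
\end{proof}

\section{Approximation algorithm}\label{s:algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The Euler genus is additive over components, and planar graphs can be embedded directly. So we may assume that $G$ is connected and nonplanar. For $g=1,2,\dots$ we run the procedure below, which either concludes that $\eg(G)>g$ or returns an embedding of Euler genus $\Oh(g\log^8g)$. We output the first embedding found. This happens for some $g\le\eg(G)\le|E(G)|$.

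We first fix the parameters. Applied to a $(c_0\lambda)$-modulator of size less than $c_2g\lambda^7$, Theorem~\ref{thm:embed} gives Euler genus at most $c_3g\lambda^8$. Here $c_3\ge3$ is an absolute constant that does not depend on $\lambda$. Let $\lambda$ be the smallest positive integer with
\[
c_3g\lambda^8\le2^\lambda .
\]
Then $\lambda=\Oh(\log g)$ and $g\le 2^\lambda$. Define $r$ and $\eta$ as in Section~\ref{s:shrink}.

We maintain a connected spanning subgraph $G'$ of $G$ and an $\eta$-modulator $X$ of $G'$. Initially $G'=G$ and $X=V(G)$. While $|X|\ge c_2g\lambda^7$, we apply Lemma~\ref{lem:shrink} to $G'$ and $X$.
\begin{itemize}
\item If it concludes that $\eg(G')>g$, then also $\eg(G)>g$, and we stop.
\item If it returns a smaller modulator, then this modulator replaces $X$.
\item If it returns a nest, then we store the nest and delete one of its central edges from $G'$. This edge lies on a cycle, so $G'$ stays connected. The set $X$ remains an $\eta$-modulator.
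\end{itemize}
The loop ends after $\Oh(|E(G)|+\log|V(G)|)$ iterations.

Next we apply Theorem~\ref{thm:embed} to $G'$ and $X$. It concludes that $\eg(G)\ge\eg(G')>g$, or it returns an embedding of $G'$ of Euler genus $h\le c_3g\lambda^8\le2^\lambda$. In the latter case we restore the deleted edges in reverse order. Each of them is a central edge of a stored nest of depth $60\lambda+3$ in the graph from which it was deleted. By Theorem~\ref{thm:irrelevant}, the Euler genus stays at most $h$ throughout. We end with an embedding of $G$ of Euler genus $\Oh(g\log^8g)$.
\end{proof}

\section{Conclusion}\label{s:conclusion}

We have shown that the Euler genus of an arbitrary graph can be approximated within a factor polylogarithmic in the optimum. We did not try to minimize the exponent. Most of the loss comes from Lemma~\ref{lem:shrink}, and by Theorem~\ref{thm:embed} a smaller modulator would improve the ratio directly. With $\eta=\Theta(\log g)$, however, the term $\eta^2g$ in that theorem keeps the present analysis from going below $\Oh(\log^2g)$. Whether a constant ratio is possible remains open.

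The orientable genus needs further ideas. Our proof of Theorem~\ref{thm:irrelevant} uses twisted handles, and this appears to be essential. Graphs in the projective plane have Euler genus at most one, yet their orientable genus grows linearly with the face-width~\cite{FHRR95}. Does the orientable genus of general graphs admit a polylogarithmic approximation as well?

\end{document}
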